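\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}

\newcommand{\disk}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\riem}{\Sigma}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sig}{\operatorname{sig}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The Schiffer and jump isomorphisms]{The Schiffer and jump isomorphisms on Riemann surfaces: the converse theorem and the sharp range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

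\begin{abstract}
Let finitely many Jordan curves separate a compact Riemann surface into $\riem_1$ and $\riem_2$, with $\riem_2$ connected. Schippers and Staubach showed that for quasicircles the Schiffer operator $T(\riem_1,\riem_2)$ and the jump operator are isomorphisms between natural $L^2$ spaces, and conjectured the converse. We prove this conjecture with no regularity assumption on the curves. More generally, for each $1<p<\infty$ we characterize the curves for which these operators are isomorphisms in $L^p$.

If the curves admit a $K$-quasiconformal reflection, we show that both operators are isomorphisms for $4K/(3K+1)<p<4K/(K-1)$, and that this range is sharp for every $K>1$. For this purpose we prove Brennan's conjecture for complex exponents, by combining the recent solution of the real case with generating functions of Legendrian surfaces.
\end{abstract}

\maketitle

\section{Introduction}
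\subsection{Results and literature}

Let $\Gamma$ be a Jordan curve dividing a compact Riemann surface $R$ into pieces $\riem_1$ and $\riem_2$. The jump problem asks for holomorphic functions on the two pieces with a prescribed difference on $\Gamma$. After differentiation it is governed by the Schiffer operator $T(\riem_1,\riem_2)$, which takes anti-holomorphic one-forms on $\riem_1$ to holomorphic one-forms on $\riem_2$. Let $V^p$ be the space of $L^p$ anti-holomorphic forms on $\riem_1$ which are orthogonal to the anti-holomorphic forms of $R$, and let $A^p_e(\riem_2)$ be the space of exact $L^p$ holomorphic forms on $\riem_2$. This paper determines when
\begin{equation}\label{eq:main}
T(\riem_1,\riem_2):V^p\longrightarrow A^p_e(\riem_2)
\end{equation}
is an isomorphism.

For $p=2$ on the sphere, V. V. Napalkov and R. S. Yulmukhametov \cite{NY} proved that this happens exactly when $\Gamma$ is a quasicircle; see also S. Merenkov \cite{Mer} and the survey \cite{SSsurvey}. E. Schippers and W. Staubach \cite{SS} proved in every genus that, for a quasicircle and $p=2$, both \eqref{eq:main} and the jump operator are isomorphisms. Systems of quasicircles were treated by these authors and M. Shirazi \cite{SSS,SSscat}. It was conjectured in \cite{SS} that either isomorphism forces $\Gamma$ to be a quasicircle, and that injectivity holds for more general curves.

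We prove both conjectures, for finite systems of arbitrary Jordan curves, which may have positive area. For $p=2$ the operator \eqref{eq:main} is always injective with dense image, and its image is closed if and only if all the curves are quasicircles (Theorem \ref{th:converse}). This is one case of a criterion valid for all $1<p<\infty$ (Theorem \ref{th:criterion}): the operator is an isomorphism if and only if $\riem_2$ is a Sobolev extension domain and the Riemann maps on the side of $\riem_1$ satisfy a weight condition. For $4/3<p<4$ the second condition is automatic.

We then find the exact range of exponents for quasicircles (Theorem \ref{th:sharp}). If $\Gamma$ admits a $K$-quasiconformal reflection, then \eqref{eq:main} is an isomorphism for
\begin{equation}\label{eq:range}
\frac{4K}{3K+1}<p<\frac{4K}{K-1},
\end{equation}
and on every $R$ there is such a curve for which it is an isomorphism for no other $p$. Hence the theorem of \cite{SS} holds in $L^p$ for all quasicircles precisely when $4/3\le p\le 4$. The same statements hold for the jump operator (Theorem \ref{th:jump}).

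The weight condition expresses the boundedness of the Bergman projection, whose connection with Brennan's conjecture was developed by H. Hedenmalm \cite{Hed}. It is equivalent to unique solvability of the Dirichlet problem in $W^{1,p}$. For that problem the interval $[4/3,4]$ is known on Lipschitz domains; see D. Jerison and C. Kenig \cite{JK} and H. Wei and M. Zinsmeister \cite{WZ}. Brennan's conjecture was recently proved by OpenAI \cite{OAI}, and I. Binder, O. Ivrii, I. Prause and S. Smirnov \cite{BIPS} gave a short proof of a stronger statement. Both papers concern real exponents. To reach \eqref{eq:range} we need the conjecture for complex exponents, which goes back to J. Becker and Ch. Pommerenke (see \cite{BP,Pra}):
\begin{equation}\label{eq:circular}
\iint_{\disk}\big|(f')^t\big|\,dA<\infty\qquad\text{for bounded univalent $f$ and all $t\in\C$ with $|t|<2$.}
\end{equation}
We prove this in a uniform form (Theorem \ref{th:brennan} and Corollary \ref{co:disk}). Section \ref{se:attributions} describes what the proof takes from \cite{OAI,BIPS}.

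\subsection{Outline of the paper}
Section \ref{se:prelim} fixes notation and reduces two analytic properties of $\riem_1$ and $\riem_2$ to the plane. Section \ref{se:schiffer} computes the kernel and image of the Schiffer operator on forms which need not be anti-holomorphic. Section \ref{se:brennan} contains the estimates for conformal maps. The isomorphism theorems are proved in Section \ref{se:iso}. The case $p=2$ does not use Section \ref{se:brennan}.

\section{Notation and preliminaries}\label{se:prelim}
\subsection{Assumptions}
We work in the following setting.
\begin{itemize}
\item $R$ is a compact Riemann surface with a fixed smooth conformal metric.
\item $\Gamma$ is a union of disjoint Jordan curves $\Gamma_1,\dots,\Gamma_n$.
\item $R\setminus\Gamma$ is the disjoint union of open sets $\riem_1$ and $\riem_2$, each with boundary $\Gamma$.
\item $\riem_2$ is connected, and $q\in\riem_2$ is fixed.
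\item $1<p<\infty$ and $p'=p/(p-1)$.
\end{itemize}

Jordan curves in surfaces are tame \cite{Eps}. So the $\Gamma_j$ have disjoint neighbourhoods $U_j$ with $(U_j,\Gamma_j)$ homeomorphic to $(\mathbb{S}^1\times(-1,1),\mathbb{S}^1\times\{0\})$. By uniformization there is a conformal map $\zeta_j$ of $U_j$ onto a plane annulus. Let $\Omega_j$ and $\Omega_j^*$ be the components of $\overline{\C}\setminus\zeta_j(\Gamma_j)$ which contain $\zeta_j(U_j\cap\riem_1)$ and $\zeta_j(U_j\cap\riem_2)$ respectively. We arrange that $\Omega_j$ is bounded, and fix a conformal map $\psi_j:\disk\to\Omega_j$. The triple $(\overline{\C},\Omega_j,\Omega_j^*)$ itself satisfies our assumptions, and we call it the $j$th \emph{planar model}. Fix also $\eta_j\in C_c^\infty(U_j)$ equal to $1$ near $\Gamma_j$.

The curve $\Gamma_j$ is a \emph{quasicircle} if $\zeta_j(\Gamma_j)$ is one. We call it a \emph{$K$-quasicircle} if there is an orientation-reversing $K$-quasiconformal map between neighbourhoods of $\Gamma_j$ which fixes $\Gamma_j$ pointwise and exchanges its sides. A curve is a quasicircle if and only if it is a $K$-quasicircle for some $K>1$. We write $k=(K-1)/(K+1)$. For standard facts on quasiconformal and univalent maps we refer to \cite{AIM,Pom}.

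\subsection{Forms and functions}
For open $\riem\subseteq R$, let $L^p_{0,1}(\riem)$ be the space of $L^p$ forms of type $(0,1)$, which we extend by zero to $R$. Let $A^p(\riem)$ be the space of $L^p$ holomorphic one-forms, $A^p_e(\riem)$ the subspace of exact ones, and $A(R)$ the space of holomorphic one-forms on $R$.

We write $\dot W^{1,p}(\riem)$ for the locally integrable functions $f$ with $df\in L^p(\riem)$. Its holomorphic and harmonic elements form the spaces $\mathcal D^p(\riem)$ and $\mathcal D^p_{\mathrm{harm}}(\riem)$. These are normed by $\|df\|_p$ together with the value at one point of each component. A subscript $q$ means that $f(q)=0$. Finally, $W_0^{1,p}(\riem)$ is the closure of $C_c^\infty(\riem)$ in $W^{1,p}(R)$.

We will use the $L^p$ Hodge decomposition: each $\mu\in L^p_{0,1}(R)$ can be written as
\begin{equation}\label{eq:hodge}
\mu=\dbar u+\overline{\omega},\qquad u\in W^{1,p}(R),\quad \omega\in A(R),\quad \|du\|_p\le C\|\mu\|_p .
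\end{equation}
Here $u$ is unique up to a constant, and $\omega=0$ if and only if $\iint_R\alpha\wedge\mu=0$ for all $\alpha\in A(R)$.

\subsection{Sobolev functions near Jordan curves}
The following lemma is a standard consequence of a Hardy-type inequality. We include the proof because $\Gamma$ may have positive area.

\begin{lemma}\label{le:vanish}
If $u\in W^{1,p}(R)$ vanishes on $\riem_2$, then $u\in W_0^{1,p}(\riem_1)$. The same holds with the sides exchanged.
\end{lemma}
\begin{proof}
It suffices to treat each $\eta_ju$. So we may assume that $u\in W^{1,p}(\C)$ has compact support and vanishes on one side of a plane Jordan curve $\gamma$. This side is open and connected. Hence there is an $r_0>0$ such that it contains an arc of every circle of radius less than $r_0$ centred on $\gamma$. Integrating $\nabla u$ along such circles gives
\[
\iint_{|w-x|<r}|u|^p\,dA\le(2\pi r)^p\iint_{|w-x|<r}|\nabla u|^p\,dA,\qquad x\in\gamma,\ r<r_0 .
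\]
Let $\gamma_r$ be the $r$-neighbourhood of $\gamma$. Cover it with bounded overlap by disks of radius $2r$ centred on $\gamma$. For small $r$ we obtain
\[
\iint_{\gamma_r}|u|^p\,dA\le Cr^p\iint_{\gamma_{2r}}|\nabla u|^p\,dA .
\]
Thus $u$, and therefore also $\nabla u$, vanishes almost everywhere on $\gamma$. The right side is then $o(r^p)$. Take cut-off functions $0\le\chi_r\le1$ which vanish on $\gamma_{r/2}$, equal $1$ off $\gamma_r$, and have gradient $O(1/r)$. It follows that $\chi_ru\to u$ in $W^{1,p}$, and mollification completes the proof.
\end{proof}

\begin{definition}
We say that $\riem_2$ is a \emph{$p$-extension domain} if every element of $\dot W^{1,p}(\riem_2)$ is the restriction of an element of $W^{1,p}(R)$.
\end{definition}

For a bounded plane Jordan domain this is the usual notion of a $W^{1,p}$-extension domain. Indeed, surjectivity of the restriction map yields a bounded extension operator \cite{HKT}. Conversely, an extension domain supports a Poincar\'e inequality, which applied to truncations gives $\dot W^{1,p}=W^{1,p}$. We need three known facts about bounded plane Jordan domains. The boundary of a $W^{1,p}$-extension domain has zero area \cite{HKT}. A quasidisk is a $W^{1,p}$-extension domain for all $p$ \cite{Jon}. A $W^{1,2}$-extension domain is a quasidisk \cite{GLV,Jon}.

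\begin{proposition}\label{pr:extension}
The surface $\riem_2$ is a $p$-extension domain if and only if every $\Omega_j^*$ is, and in that case $\Gamma$ has zero area. If all $\Gamma_j$ are quasicircles, this holds for every $p$. If it holds for $p=2$, then all $\Gamma_j$ are quasicircles.
\end{proposition}
\begin{proof}
Suppose that every $\Omega_j^*$ is a $p$-extension domain, and let $f\in\dot W^{1,p}(\riem_2)$. Since $d\eta_j$ vanishes near $\Gamma$, the function $(\eta_jf)\circ\zeta_j^{-1}$, continued by zero, is in $\dot W^{1,p}(\Omega_j^*)$. Let $f_j$ be an extension of it to the sphere. Then $\sum_j\eta_j\,(f_j\circ\zeta_j)$ is in $W^{1,p}(R)$ and agrees with $f$ in $\riem_2$ near $\Gamma$, so $f$ extends. The same argument with the cut-off $\eta_j\circ\zeta_j^{-1}$ gives the converse. The other claims follow from the three facts, applied to bounded M\"obius images of the $\Omega_j^*$.
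\end{proof}

\subsection{The Bergman projection}
Set $N^p=\dbar W_0^{1,p}(\riem_1)$. By \eqref{eq:hodge} and the Poincar\'e inequality, this is a closed subspace of $L^p_{0,1}(\riem_1)$. We will need to know when
\begin{equation}\label{eq:split}
L^p_{0,1}(\riem_1)=\overline{A^p(\riem_1)}\oplus N^p,
\end{equation}
where the bar denotes complex conjugation.

A Carleson box is a set $\square=\{re^{i\vartheta}:1-l<r<1,\ |\vartheta-\vartheta_0|<\pi l\}$ with $0<l\le1$. Denote the area average over it by $\langle\cdot\rangle_\square$. For a conformal map $\psi$ of $\disk$, consider the condition
\begin{equation}\tag{$B_p$}\label{eq:Bp}
\sup_\square\ \big\langle|\psi'|^{2-p}\big\rangle_\square^{1/p}\,\big\langle|\psi'|^{2-p'}\big\rangle_\square^{1/p'}<\infty .
\end{equation}
By the theorem of D. B\'ekoll\'e and A. Bonami \cite{BB}, it holds if and only if the Bergman projection of $\disk$ is bounded on $L^p(|\psi'|^{2-p}dA)$. By a change of variables, this means that the Bergman projection of $\psi(\disk)$ is bounded on $L^p$.

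\begin{proposition}\label{pr:split}
The decomposition \eqref{eq:split} holds if and only if every $\psi_j$ satisfies \eqref{eq:Bp}.
\end{proposition}
\begin{proof}
By Weyl's lemma, the annihilator of $N^p$ under the $L^2$ pairing is $\overline{A^{p'}(\riem_1)}$. So \eqref{eq:split} holds for $p=2$, and by duality it holds for $p$ if and only if it holds for $p'$. Since \eqref{eq:Bp} has the same symmetry, we may assume that $p\ge2$. Let $\Pi$ be the orthogonal projection onto $\overline{A^2(\riem_1)}$. We claim that \eqref{eq:split} is equivalent to each of the following.
\begin{enumerate}
\item[(a)] $\Pi$ maps $L^p_{0,1}(\riem_1)$ into itself.
\item[(b)] If $u\in W_0^{1,2}(\riem_1)$ and $\partial\dbar u$ agrees on $\riem_1$ with an element of $W^{-1,p}(R)$, then $u\in W^{1,p}(R)$.
\end{enumerate}
Clearly \eqref{eq:split} implies (a). Assume (a), and let $u$ be as in (b). After changing the given distribution inside $\riem_2$ so that it has mean zero, we can write it as $\partial\dbar v$ with $v\in W^{1,p}(R)$. Then $v-u$ is harmonic in $\riem_1$, so $\dbar u=(I-\Pi)(\dbar v|_{\riem_1})\in L^p$. Now \eqref{eq:hodge} gives (b).

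Assume (b). Write $\mu\in L^p_{0,1}(\riem_1)$ as $\Pi\mu+\dbar u$ with $u\in W_0^{1,2}(\riem_1)$. Then $\partial\dbar u=\partial\mu$ on $\riem_1$, so $u\in W_0^{1,p}(\riem_1)$ by (b) and Lemma \ref{le:vanish}. This gives \eqref{eq:split}, the sum being direct already in $L^2$.

Any $u$ satisfying the hypothesis of (b) is in $W^{1,p}_{\mathrm{loc}}(\riem_1)$ by interior regularity. Since $d\eta_j$ vanishes near $\Gamma$, the function $(\eta_ju)\circ\zeta_j^{-1}$ satisfies the same hypothesis in the $j$th planar model. Functions are transferred from the model to $R$ in the same way. Hence (b) holds on $R$ if and only if it holds in every model. In the $j$th model, (a) is equivalent to \eqref{eq:Bp} for $\psi_j$ by the closed graph theorem.
\end{proof}

\section{The Schiffer operator on $L^p$ forms}\label{se:schiffer}
\subsection{Definitions}
Let $g(w;z,q)$ be Green's function of $R$. It is harmonic in $w$ except for the singularities $-\log|w-z|$ and $\log|w-q|$. As in \cite{SS}, put
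\[
L_R(z,w)=-\frac1{\pi i}\partial_z\partial_wg(w;z,q),\qquad
T\mu(z)=\iint_{\riem_1,w}L_R(z,w)\wedge\mu(w),\quad z\in\riem_2 .
\]
The Schiffer operator $T(\riem_1,\riem_2)$ is the restriction of $T$ to anti-holomorphic forms. We first study $T$ on the larger of the two spaces
\[
X^p=\Big\{\mu\in L^p_{0,1}(\riem_1):\iint_{\riem_1}\alpha\wedge\mu=0\ \text{for all }\alpha\in A(R)\Big\},\qquad
V^p=X^p\cap\overline{A^p(\riem_1)} .
\]
For $\mu\in X^p$ let $u_\mu\in W^{1,p}(R)$ be the solution of $\dbar u_\mu=\mu$ with $u_\mu(q)=0$. It is holomorphic on $\riem_2$. At any point $z$ near which $\mu$ is smooth, Stokes' theorem gives the Cauchy--Pompeiu formula
\begin{equation}\label{eq:pompeiu}
u_\mu(z)=-\frac1{\pi i}\iint_{\riem_1,w}\partial_wg(w;z,q)\wedge\mu(w).
\end{equation}
Therefore $T\mu=du_\mu|_{\riem_2}$, and $T:X^p\to A^p_e(\riem_2)$ is bounded. The use of such area integrals for jump problems on rough plane curves is well established; see for instance \cite{WZ2} and the references there.

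\subsection{Kernel and image}
\begin{theorem}\label{th:kernel}
The operator $T:X^p\to A^p_e(\riem_2)$ has kernel $N^p$ and dense image. It is surjective if and only if $\riem_2$ is a $p$-extension domain.
\end{theorem}
\begin{proof}
Note that $N^p\subseteq X^p$. Since $\riem_2$ is connected, $T\mu=0$ if and only if $u_\mu$ vanishes on $\riem_2$. By Lemma \ref{le:vanish} this is equivalent to $\mu\in N^p$.

Suppose that $\riem_2$ is a $p$-extension domain. Extend a given $f\in\mathcal D^p(\riem_2)$ to $u\in W^{1,p}(R)$. Since $\Gamma$ has zero area, $\dbar u\in X^p$, and $T\dbar u=df$.

Conversely, suppose that $T$ is surjective. Then every element of $\mathcal D^p(\riem_2)$ extends to $W^{1,p}(R)$. Let $f\in\dot W^{1,p}(\riem_2)$ be arbitrary. Restriction of $A(R)$ to $\riem_1$ is injective, so there is a $\mu\in L^p_{0,1}(\riem_1)$ such that $\dbar f+\mu$ annihilates $A(R)$. By \eqref{eq:hodge}, $\dbar f+\mu=\dbar v$ for some $v\in W^{1,p}(R)$. Now $f-v$ is in $\mathcal D^p(\riem_2)$ and so extends. Hence $f$ extends.

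To prove density, let $\nu\in L^{p'}_{0,1}(\riem_2)$ satisfy $\iint_{\riem_2}T\mu\wedge\nu=0$ for all $\mu\in X^p$. Write $\nu=\dbar v+\overline\omega$ as in \eqref{eq:hodge}. Since $dv+\overline\omega$ is closed,
\[
0=\iint_Rdu_\mu\wedge(dv+\overline\omega)=\iint_{\riem_2}T\mu\wedge\nu+\iint_{\riem_1}\mu\wedge\partial v .
\]
So $\partial v$ annihilates $X^p$, and hence agrees on $\riem_1$ with some $\alpha\in A(R)$. The form $\theta=dv+\overline\omega-\alpha$ is closed, vanishes on $\riem_1$, and has $(0,1)$-part $\nu$.

The set $U_j\cap\riem_1$ is connected and carries the fundamental group of $U_j$. So on $U_j$ we have $\theta=dv_j$, where $v_j$ vanishes on $U_j\cap\riem_1$. By Lemma \ref{le:vanish}, $v_0=\sum_j\eta_jv_j$ is in $W_0^{1,p'}(\riem_2)$. Moreover $\theta-dv_0$ is closed and has compact support in $\riem_2$. Thus for $f\in\mathcal D^p(\riem_2)$,
\[
\iint_{\riem_2}df\wedge\nu=\iint_{\riem_2}df\wedge dv_0+\iint_{\riem_2}df\wedge(\theta-dv_0)=0 .
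\]
The Hahn--Banach theorem completes the proof.
\end{proof}

\section{Brennan's conjecture for complex exponents}\label{se:brennan}
\subsection{Attributions}\label{se:attributions}
Let $F$ be univalent in the upper half-plane $\mathbb H=\{z=x+iy:y>0\}$. For a real exponent $t$ and $Q=2-t$, the argument of \cite{OAI}, as simplified in the disk in \cite{BIPS}, studies the potentials
\[
m\log y-\re\big(Q\log(F(z)-\xi)\big),\qquad\xi\in\C .
\]
Their critical points are the solutions of $G(z)=\xi$, where $G=F-i(Q/m)yF'$. Superharmonicity implies that above any level there are at least as many maxima as saddles. Integration in $\xi$, followed by an integration by parts, turns this count into an estimate for $|F'|^t$. We take this whole scheme from those papers.

When $Q$ is not real, the potential is multivalued for $\xi\in F(\mathbb H)$, and the count by superlevel sets is not available. However, the critical points still have well-defined heights, given by $\log F'$. Our observation is that they form a Legendrian surface which is embedded because $F$ is injective. A theorem of contact topology then provides a single-valued function of more variables with the same critical points and heights. The minimax value and its monotonicity, which we use to locate the one unpaired saddle, are ideas of C. Viterbo \cite{Vit}; see also \cite{CN}. The holomorphic motion argument in Section \ref{se:weights} follows K. Astala \cite{Ast}, I. Prause and S. Smirnov \cite{PS}, and Prause \cite{Pra}, who related complex exponents to sharp estimates for quasidisks.

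\subsection{Counting critical points}
Let $M$ be a manifold. A submanifold of $J^1M=T^*M\times\mathbb R$ is \emph{Legendrian} if it has the dimension of $M$ and the differential of the last coordinate agrees on it with the canonical one-form. A smooth function $S(\xi,v)$ on an open subset of $M\times\mathbb R^N$ \emph{generates} a Legendrian $\Lambda$ if $0$ is a regular value of $d_vS$ and $(\xi,v)\mapsto(\xi,d_\xi S,S)$ is a diffeomorphism of $\{d_vS=0\}$ onto $\Lambda$. In that case $S(\xi,\cdot)$ is a Morse function exactly when $\xi$ is a regular value of the projection $\Lambda\to M$.

\begin{theorem}[M. Chaperon \cite{Cha}, Yu. Chekanov \cite{Che}; see also \cite{CN}]\label{th:chekanov}
Let $M$ be a closed manifold and let $\Lambda_\tau$, $0\le\tau\le1$, be a smooth isotopy of embedded Legendrian submanifolds of $J^1M$ starting at the zero section. Then the $\Lambda_\tau$ are generated by a smooth family of functions $S_\tau$ on some $M\times\mathbb R^N$, which outside a compact set equal a fixed non-degenerate quadratic form in $v$.
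\end{theorem}

We also need a classical fact on signatures, cf. \cite{Hor}. Here $\sig$ denotes the number of positive eigenvalues minus the number of negative ones.

\begin{lemma}\label{le:signature}
If $S$ and $\tilde S$ generate the same $\Lambda\subset J^1\mathbb R^2$, then $\sig d_v^2S-\sig d^2_{\tilde v}\tilde S$, evaluated at corresponding points, is locally constant on $\Lambda$.
\end{lemma}
\begin{proof}
Write tangent vectors to $\Lambda$ as $(\dot\xi,\dot\pi)$, where $\pi$ is the cotangent coordinate. They form a Lagrangian plane. So near a given point there is a $c\in\mathbb R$ such that no non-zero tangent vector satisfies $\dot\pi=c\dot\xi$.

Let $b$ be the Hessian of $S-c|\xi|^2/2$ in all variables, and let $E$ be the space of $v$-directions. The $b$-orthogonal space $E^\perp$ is the tangent space of $\{d_vS=0\}$. For a vector $e\in E^\perp$, the functional $b(e,\cdot)$ is $\langle\dot\pi-c\dot\xi,d\xi\rangle$. Hence $b$ is non-degenerate, so $\sig b$ is locally constant, and $\sig b|_{E^\perp}$ depends only on $\Lambda$ and $c$. The claim follows from the identity $\sig b=\sig b|_E+\sig b|_{E^\perp}$, which holds for any subspace $E$ when $b$ is non-degenerate.
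\end{proof}

Fix $Q\in\C\setminus\{0\}$ and an affine function $\phi_*(w)=\delta\im w+c_0$ with $\delta>0$. Call a smooth function $\phi:\C\to\mathbb R$ \emph{admissible} if it has no critical points and equals $\phi_*$ outside a compact set. For such $\phi$ define
\begin{equation}\label{eq:PGH}
P=2i\,\frac{\partial\phi}{\partial w},\qquad G=w-\frac{iQ}{P},\qquad H=\phi+\re(Q\log P),
\end{equation}
where $\log P$ is the continuous branch on $\C$ which is real near infinity. We call $H$ the \emph{height}. The Jacobian of $G$ is denoted by $J_G$.

\begin{proposition}\label{pr:count}
Let $\phi_\tau$, $0\le\tau\le1$, be a smooth family of admissible functions, equal to $\phi_*$ outside one compact set, with $\partial_\tau\phi_\tau\le0$. Let $P_\tau$, $G_\tau$, $H_\tau$ be given by \eqref{eq:PGH}. The following holds for almost every $\xi\in\C$. If at each point of $G_1^{-1}(\xi)$ either $J_{G_1}>0$ or $\Delta\phi_1\le0$, then
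\[
\sum_{G_1(w)=\xi,\ H_1(w)>h}\sgn J_{G_1}(w)\le0\qquad\text{for all } h\ge\max\{H_0(w):G_0(w)=\xi\}.
\]
\end{proposition}
\begin{proof}
We first construct generating functions. Identify $(\xi,P)\in\C^2$ with the covector $\im(P\,d\xi)$ at $\xi$. For admissible $\phi$ we have $d\phi=\im(P\,dw)$, so
\[
\im(P\,dG)=d\phi+\re(Q\,dP/P)=dH .
\]
Thus $w\mapsto(G,P,H)$ is Legendrian. It is an embedding, because $w=G+iQ/P$. Near infinity $G$ is a translation, and the surface is the one-jet of the affine function
\[
H_*(\xi)=\phi_*(\xi)+(1+\log\delta)\re Q .
\]
Subtract the one-jet of $H_*$ and add the point at infinity. The result is an embedded Legendrian sphere $\Lambda(\phi,Q)\subset J^1\overline{\C}$. This construction also makes sense for $Q=0$, where it gives the one-jet of $\phi-\phi_*$.

Join the zero section linearly to $\Lambda(\phi_0,0)$. Continue through $\Lambda(\phi_0,sQ)$, $0\le s\le1$, and then through $\Lambda(\phi_\tau,Q)$. A monotone change of parameter, which does not affect the hypotheses, makes this a smooth isotopy. Apply Theorem \ref{th:chekanov} and add $H_*$ back. We obtain a smooth family $S_\tau$ on $\C\times\mathbb R^N$ generating $(G_\tau,P_\tau,H_\tau)$. The critical points of $S_\tau(\xi,\cdot)$ correspond to the points of $G_\tau^{-1}(\xi)$, and the critical values are their heights.

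Next we compare indices. Locally the same surface is generated by
\[
\ell_\tau(\xi,w)=\phi_\tau(w)+\re\Big(Q\log\frac{iQ}{w-\xi}\Big),
\]
with the branch which matches $\log P_\tau$. Indeed,
\[
2i\,\frac{\partial\ell_\tau}{\partial w}=\frac{P_\tau}{w-\xi}\,(G_\tau(w)-\xi),\qquad
2i\,\frac{\partial\ell_\tau}{\partial\xi}=\frac{iQ}{w-\xi}.
\]
At a critical point, the Hessian $d_w^2\ell_\tau$ has trace $\Delta\phi_\tau$, and by the first formula its determinant is $-|P_\tau/(w-\xi)|^2J_{G_\tau}$. Let $\xi$ be a regular value of $G_1$ satisfying the hypothesis. Then $\ell_1(\xi,\cdot)$ has index $1$ at the critical points with $J_{G_1}>0$, and index $2$ at those with $J_{G_1}<0$. The Legendrian surface is connected. So by Lemma \ref{le:signature} there is an integer $d$ such that the corresponding indices of $S_1(\xi,\cdot)$ are $d$ and $d+1$.

Now put $E^h_\tau=\{v:S_\tau(\xi,v)\le h\}$. Let $E^-$ be this set for a fixed very negative $h$; it does not depend on $\tau$. With coefficients in $\mathbb Z/2$, the homology $\mathrm H_*(\mathbb R^N,E^-)$ is one-dimensional. Let $\sigma(\tau)$ be the infimum of those $h$ for which
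\[
\mathrm H_*(E^h_\tau,E^-)\longrightarrow \mathrm H_*(\mathbb R^N,E^-)
\]
is onto. By the minimax principle, $\sigma(\tau)$ is a critical value. It changes by at most the supremum of the change in $S_\tau(\xi,\cdot)$, so it is a Lipschitz function of $\tau$.

By the theorems of Sard and Fubini, almost every $\xi$ is a regular value of $G_1$ and of $G_\tau$ for almost every $\tau$. Near such a $\tau$, the fibre $G_\tau^{-1}(\xi)$ consists of finitely many smooth branches $w_i(\tau)$. Since these are critical points of $\ell_\tau(\xi,\cdot)$,
\[
\frac{d}{d\tau}H_\tau(w_i(\tau))=\frac{d}{d\tau}\ell_\tau(\xi,w_i(\tau))=(\partial_\tau\phi_\tau)(w_i(\tau))\le0 .
\]
If $\sigma$ is differentiable at such a $\tau$, its derivative is one of these numbers. Therefore
\[
\sigma(1)\le\sigma(0)\le\max\{H_0(w):G_0(w)=\xi\}.
\]

Finally, let $h>\sigma(1)$ be a regular value of $S_1(\xi,\cdot)$, and consider the exact sequence
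\[
\mathrm H_d(E_1^h,E^-)\to \mathrm H_d(\mathbb R^N,E^-)\to \mathrm H_d(\mathbb R^N,E_1^h)\to \mathrm H_{d-1}(E_1^h,E^-).
\]
The first map is onto. The last group vanishes, as there are no critical points of index $d-1$. So $\mathrm H_d(\mathbb R^N,E_1^h)=0$. By Morse theory, the number of critical points above $h$ of index $d+1$, minus the number of index $d$, is then $\dim\mathrm H_{d+1}(\mathbb R^N,E_1^h)\ge0$. This is the required inequality. It extends to all $h\ge\sigma(1)$ by continuity from the right.
\end{proof}

\subsection{The integral estimate}
Let $\mathcal F$ be the class of univalent functions on $D=\mathbb H\cup\{|z|>1\}$ with $F(z)=z+O(1/z)$ at infinity. We use the branch of $\log F'$ which vanishes at infinity. Let $B=\{|x|<4,\ 0<y<1\}$.

\begin{theorem}\label{th:brennan}
For every $0<s<2$ there is a constant $C_s$ such that
\[
\iint_B\exp\big(s\,|\log F'|\big)\,dA\le C_s\qquad\text{for all }F\in\mathcal F .
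\]
\end{theorem}
\begin{proof}
It suffices to prove that, for $|t|=2$, $t\ne2$ and $\epsilon>0$,
\begin{equation}\label{eq:goal}
\iint_By^\epsilon\,\big|(F')^t\big|\,dA\le C(t,\epsilon).
\end{equation}
Indeed, fix $\beta\in(s/2,1)$. There are finitely many such $t_i$ with $s|\lambda|\le\beta\max_i\re(t_i\lambda)$ for all $\lambda\in\C$. Each $\iint_B|(F')^{t_i}|^\beta dA$ is bounded by H\"older's inequality and \eqref{eq:goal} with $\epsilon<(1-\beta)/\beta$.

\smallskip
\emph{Step 1: normalizations.} Replace $F$ by $F(z+i\rho)-i\rho$ with $0<\rho<1$. By Fatou's lemma it is enough to bound these functions uniformly. So $F$ is now univalent on $\{y>-\rho\}\cup\{|z|>2\}$. Constants $C$ and $C_0$ below depend only on $t$ and $\epsilon$, while constants $C_F$ may also depend on $F$. The area and distortion theorems give $|F-z|\le C$ and $y|F''/F'|\le C$ on $\mathbb H$, and
\begin{equation}\label{eq:tame}
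|\log F'|+|F''|\le C\qquad\text{if } y\ge1\text{ or }|x|\ge4 .
\end{equation}
Put $Q=2-t$, $a=\re Q>0$ and $m=a+\epsilon$. On $B$ define
\[
G=F-\frac{iQ}{m}\,yF',\qquad W=m^ay^\epsilon\big|(F')^{-Q}\big| .
\]
Then $|F|+|G|\le C_0$ on $B$, and differentiation gives
\begin{equation}\label{eq:jacobian}
J_G=\frac{|Q|^2}{m^2}\,|F'|^2\left(\Big|\frac mQ-\frac12-iy\frac{F''}{F'}\Big|^2-\frac14\right).
\end{equation}
In particular $\iint_B|J_G|\,dA\le C\iint_B|F'|^2dA\le C$.

\smallskip
\emph{Step 2: an admissible family.} The map $F$ is univalent near a closed spherical disk which contains $\overline{\mathbb H}\cup\{\infty\}$ in its interior. Extend it from this disk to a diffeomorphism of the sphere, still called $F$. Let $Y=\im F^{-1}$ and $Z=2i\,\partial Y/\partial w$. Then $Y-\im w$ is bounded, $Z$ has no zeros, and $Z\to1$ at infinity. The branch of $\log Z$ which vanishes at infinity is bounded, and so is the gradient of $1/Z$. On $\{Y>0\}=F(\mathbb H)$ the function $Y$ is harmonic, and $\log Z(F(z))=-\log F'(z)$.

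Let $\delta<\min(1,m)$ and $y_0<1$ be small positive numbers, to be chosen depending on $F$. Set
\[
c_F=\min\big(\tfrac14,\inf|Z|\big),\qquad r_1=C_0+\frac{|Q|}{c_F\delta},\qquad r_2=1+\max_{|w|\le r_1}|Y| .
\]
Choose a smooth function $\Phi$ on $\mathbb R$, concave on $[-r_2,\infty)$, with $\Phi'\ge\delta$ everywhere and
\[
\Phi=m\log y\ \text{ on }[y_0,1],\qquad
\Phi'=\frac{2m}{y_0}\ \text{ on }\Big[-r_2,\frac{y_0}4\Big],\qquad
\Phi'=\delta\ \text{ off }[-r_2-1,2].
\]
Write $\Phi(y)=\delta y+c_0+\Psi(y)$, where $c_0=\Phi(2)-2\delta\le m$. Then $\Psi$ is bounded, non-decreasing and non-positive. Let $0\le\chi\le1$ be smooth and compactly supported, with $\chi=1$ on $\{|w|\le r_3\}$ and $|\nabla\chi|\le1/r_3$. Define
\[
\phi_\tau=\delta\im w+c_0+\chi\,\big[\delta(Y-\im w)+\tau\Psi(Y)\big].
\]
Then $\partial_\tau\phi_\tau\le0$, and as $r_3\to\infty$ with the other parameters fixed,
\[
P_\tau=(1-\chi)\delta+\chi\,\big(\delta+\tau\Psi'(Y)\big)Z+O(1/r_3).
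\]
Choose $r_3>r_1$ so large that $\re Z\ge1/2$ and $\re P_\tau\ge\delta/4$ for $|w|\ge r_3$. For $|w|\le r_3$ the error term vanishes, and
\[
\log P_\tau=\log\big(\delta+\tau\Psi'(Y)\big)+\log Z .
\]
Thus $|P_\tau|\ge c_F\delta$ everywhere, and the family is admissible. Moreover, if $|\xi|\le C_0$ then $G_\tau^{-1}(\xi)\subset\{|w|\le r_1\}$.

\smallskip
\emph{Step 3: heights and indices.} Let $|\xi|\le C_0$. On $G_0^{-1}(\xi)$ we have $\delta Y\le C_F$, so
\[
H_0=\delta Y+c_0+a\log\delta+\re(Q\log Z)\le C_F+a\log\delta .
\]
Fix $\delta$ so small that this is negative. On $\{|w|\le r_1\}$ we have $\phi_1=\Phi(Y)$ and
\[
H_1=\Phi(Y)+a\log\Phi'(Y)+\re(Q\log Z).
\]
Consider a point $w=F(z)$ of $G_1^{-1}(\xi)$, so that $Y(w)=y$.
\begin{itemize}
\item If $y\le y_0$, then $H_1\le\epsilon\log y_0+C_F$, which is negative for small $y_0$.
\item If $y\ge1$, then $|w-\xi|=|QF'|/\Phi'\le C/\delta$ by \eqref{eq:tame}. Hence $\delta y\le C$. Since $\Phi\le\delta y+m$ and $\Phi'\le m$, we get $H_1\le C$.
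\item If $y_0<y<1$ and $|x|\ge4$, then $H_1\le C$ by \eqref{eq:tame}.
\end{itemize}
On the remaining set $B\cap\{y>y_0\}$ we have $G_1\circ F=G$ and $\exp(H_1\circ F)=W$. For small $y_0$ we also have $W\le1$ on $B\cap\{y\le y_0\}$.

At points of $G_1^{-1}(\xi)$ with $Y>0$ we have $\Delta\phi_1=\Phi''(Y)|\nabla Y|^2\le0$. Near those with $Y\le0$ we have $G_1=w-iQy_0/(2mZ)$, so $J_{G_1}>0$ there if $y_0$ is small. Fix $y_0$ to meet these requirements.

Proposition \ref{pr:count} now gives a constant $W_0\ge1$, \emph{independent of $F$}, such that for almost every $\xi$ and all $\lambda\ge W_0$,
\[
\sum_{z\in B,\ G(z)=\xi,\ W(z)>\lambda}\sgn J_G(z)\le0 .
\]
(For $|\xi|>C_0$ the sum is empty.) Integrate in $\lambda$ and then in $\xi$. The area formula gives $\iint_B(W-W_0)_+J_G\,dA\le0$. Consequently
\begin{equation}\label{eq:signed}
\iint_BWJ_G\,dA\le W_0\iint_B|J_G|\,dA\le C .
\end{equation}

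\smallskip
\emph{Step 4: integration by parts.} Let $f=(F')^{t/2}$, $U=|f|^2$ and $\gamma=\frac t2\big(\frac12-\frac mQ\big)$. Since $|t|=2$, formula \eqref{eq:jacobian} shows that $WJ_G$ is $m^{a-2}|Q|^2$ times
\[
y^\epsilon\Big(|iyf'+\gamma f|^2-\frac U4\Big)
=y^\epsilon\Big(\frac{y^2}4\Delta U+y\,(\re\gamma)\,U_y+y\,(\im\gamma)\,U_x+\Big(|\gamma|^2-\frac14\Big)U\Big).
\]
Integrate by parts over $B$. The boundary terms on $y=0$ vanish, since $U$ is smooth on $\overline B$. Those on the other three sides are bounded by \eqref{eq:tame}. The resulting coefficient of $\iint_By^\epsilon U\,dA$ is
\[
\frac{(1+\epsilon)(2+\epsilon)}4-(1+\epsilon)\re\gamma+|\gamma|^2-\frac14
=\Big|\gamma-\frac{1+\epsilon}2\Big|^2+\frac\epsilon4>0 .
\]
Since $U=|(F')^t|$, the estimate \eqref{eq:goal} follows from \eqref{eq:signed}.
\end{proof}

Let $\mathcal S$ be the class of univalent functions on $\disk$ with $f(0)=0$ and $f'(0)=1$.

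\begin{corollary}\label{co:disk}
For $0<s<2$,
\[
\sup_{f\in\mathcal S}\iint_\disk\exp\Big(s\,\Big|\log\frac{z^2f'(z)}{f(z)^2}\Big|\Big)\,dA<\infty .
\]
Furthermore, \eqref{eq:circular} holds.
\end{corollary}
\begin{proof}
Let $\kappa$ map $D\cup\{\infty\}$ conformally onto $\disk$ with $\kappa(\infty)=0$. It continues conformally across $(-1,1)$. For each $\vartheta$, an affine image $F$ of $1/f(e^{i\vartheta}\kappa)$ lies in $\mathcal F$. The difference between $\log F'$ and $\log(z^2f'/f^2)$ evaluated at $e^{i\vartheta}\kappa$ is a fixed function, bounded on $B'=B\cap\{|x|<1/2\}$. Finitely many rotations of $\kappa(B')$ cover an annulus $r<|z|<1$. So the first claim follows from Theorem \ref{th:brennan} and the compactness of $\mathcal S$.

If $f\in\mathcal S$ is bounded, then $\log(f/z)$ has finite Dirichlet integral, so its square is $O(\log\frac{e}{1-|z|})$. Hence $\exp|\log(f/z)|$ is integrable to every power, and H\"older's inequality gives \eqref{eq:circular}.
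\end{proof}

\subsection{Consequences for the weight condition}\label{se:weights}
The first consequence requires only real exponents, and is the implication found by Hedenmalm \cite{Hed}.

\begin{corollary}\label{co:allcurves}
If $4/3<p<4$, every univalent function $\psi$ on $\disk$ satisfies \eqref{eq:Bp}.
\end{corollary}
\begin{proof}
The integrals $\iint_\disk|f'|^tdA$ are bounded on $\mathcal S$ for each $-2<t<2/3$. For $t<0$ this follows from Corollary \ref{co:disk} and $|f(z)/z|\ge1/4$. For $t>0$ it follows from H\"older's inequality and the estimate
\[
\int_0^{2\pi}|f'(re^{i\vartheta})|^t\,d\vartheta\le C_t(1-r)^{1-3t},\qquad f\in\mathcal S,\ t>2/5,
\]
of J. Feng and T. MacGregor \cite{FM}. Apply this bound to the Koebe transform of $\psi$ at $z_\square=(1-l)e^{i\vartheta_0}$. It gives $\langle|\psi'|^t\rangle_\square\le C|\psi'(z_\square)|^t$ for $t=2-p$ and $t=2-p'$. Since
\begin{equation}\label{eq:cancel}
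\frac{2-p}{p}+\frac{2-p'}{p'}=0,
\end{equation}
condition \eqref{eq:Bp} follows.
\end{proof}

\begin{theorem}\label{th:weights}
Let $K>1$, and suppose that the conformal map $\psi$ of $\disk$ extends to a $K$-quasiconformal map of a neighbourhood of $\overline\disk$ into $\C$. Then \eqref{eq:Bp} holds in the range \eqref{eq:range}.
\end{theorem}
\begin{proof}
Let $\mu$ be a Beltrami coefficient supported in the lower half of $\disk$, with $|\mu|\le k$. For $|\lambda|<1$, let $F_\lambda\in\mathcal F$ be the principal solution of the Beltrami equation with coefficient $\lambda\mu/k$. For $z\in B$, the function $\log F_\lambda'(z)$ is holomorphic in $\lambda$ and vanishes at $\lambda=0$. So for $0<s<2$ and compact $E\subset B$, the function
\[
\lambda\longmapsto\iint_E\exp\Big(s\,\Big|\frac{\log F'_\lambda}{\lambda}\Big|\Big)\,dA
\]
is continuous and subharmonic. Fix $\rho$ with $\max(k,s/2)<\rho<1$. On $|\lambda|=\rho$ this function is at most $C_{s/\rho}$, by Theorem \ref{th:brennan}. The maximum principle at $\lambda=k$ gives, for $F=F_k$,
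\begin{equation}\label{eq:amplified}
\iint_B|F'|^t\,dA\le C(t,k),\qquad -2/k<t<2/k .
\end{equation}

Given a Carleson box with $l$ small, the map $z\mapsto\psi(e^{i\vartheta_0+20ilz})$ is $K$-quasiconformal on $\disk$ and conformal on its upper half. Let $\mu$ be its Beltrami coefficient, and let $F$ be as above. The map then factors as $\kappa\circ F$ with $\kappa$ conformal on $F(\disk)$. The hyperbolic diameter of $F(\{|z|\le1/2\})$ in $F(\disk)$ is bounded in terms of $K$. By Koebe's theorem there is thus a number $c_\square>0$ such that
\[
|\psi'(e^{i\vartheta_0+20ilz})|\asymp c_\square\,|F'(z)|,\qquad|z|<1/2,\ y>0,
\]
with constants depending only on $K$. This half-disk covers $\square$, so \eqref{eq:amplified} gives $\langle|\psi'|^t\rangle_\square\le Cc_\square^{\,t}$ for $|t|<2/k$.

The range \eqref{eq:range} says exactly that $|2-p|<2/k$ and $|2-p'|<2/k$. By \eqref{eq:cancel}, the bound in \eqref{eq:Bp} holds for small boxes. In particular both weights are integrable on $\disk$, which takes care of the large boxes.
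\end{proof}

\section{The isomorphism theorems}\label{se:iso}
\subsection{Isomorphism theorems for the Schiffer operator}
We begin with the general criterion.

\begin{theorem}\label{th:criterion}
Let $1<p<\infty$. The operator $T(\riem_1,\riem_2):V^p\to A^p_e(\riem_2)$ is an isomorphism if and only if
\begin{enumerate}
\item[$(1)$] $\riem_2$ is a $p$-extension domain, and
\item[$(2)$] every $\psi_j$ satisfies \eqref{eq:Bp}.
\end{enumerate}
For $4/3<p<4$ condition $(2)$ always holds, and the operator is always injective with dense image.
\end{theorem}
\begin{proof}
By Theorem \ref{th:kernel}, the restriction of $T$ to $V^p$ is bijective if and only if (1) holds and $X^p=V^p\oplus N^p$. The inverse is then bounded, by the open mapping theorem. The $L^2(\riem_1)$ inner product is non-degenerate on the finite-dimensional space $E=\overline{A(R)}|_{\riem_1}$, so
\[
L^p_{0,1}(\riem_1)=X^p\oplus E,\qquad\overline{A^p(\riem_1)}=V^p\oplus E .
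\]
Since $N^p\subseteq X^p$, the equality $X^p=V^p\oplus N^p$ is therefore equivalent to \eqref{eq:split}. By Proposition \ref{pr:split} it is equivalent to (2). Whenever it holds, $T$ is injective on $V^p$ and $T(V^p)=T(X^p)$ is dense. The last claim now follows from Corollary \ref{co:allcurves}.
\end{proof}

For $p=2$ we obtain the statements conjectured in \cite{SS}.

\begin{theorem}\label{th:converse}
The operator $T(\riem_1,\riem_2):V^2\to A^2_e(\riem_2)$ is injective and has dense image. The following are equivalent.
\begin{enumerate}
\item[$(1)$] It is an isomorphism.
\item[$(2)$] Its image is closed.
\item[$(3)$] Every $\Gamma_j$ is a quasicircle.
\end{enumerate}
\end{theorem}
\begin{proof}
Condition \eqref{eq:Bp} is trivial for $p=2$. Combine Theorem \ref{th:criterion} with Proposition \ref{pr:extension}.
\end{proof}

\begin{remark}
For $p\ne2$, condition (1) of Theorem \ref{th:criterion} also has a geometric form. Let $\Omega$ be a bounded M\"obius image of $\Omega_j^*$ and let $r=\min(p,p')$. Then $\Omega$ is a $p$-extension domain if and only if any two points $z_1,z_2$ can be joined by a curve $\gamma$ with
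\[
\int_\gamma\operatorname{dist}(z,\partial\Omega)^{1-r}\,|dz|\le C|z_1-z_2|^{2-r}.
\]
The points and curves are taken in $\Omega$ if $p>2$ (P. Shvartsman \cite{Shv}), and in $\C\setminus\Omega$ if $p<2$ (P. Koskela, T. Rajala and Y. R.-Y. Zhang \cite{KRZ}).
\end{remark}

\begin{theorem}\label{th:sharp}
Let $K>1$. If every $\Gamma_j$ is a $K$-quasicircle, then $T(\riem_1,\riem_2):V^p\to A^p_e(\riem_2)$ is an isomorphism for
\[
\frac{4K}{3K+1}<p<\frac{4K}{K-1}.
\]
Every compact Riemann surface contains a separating $K$-quasicircle for which it is an isomorphism for no other $p$. In particular, it is an isomorphism for all systems of quasicircles if and only if $4/3\le p\le4$.
\end{theorem}
\begin{proof}
Condition (1) of Theorem \ref{th:criterion} holds by Proposition \ref{pr:extension}. Let $\iota$ be the reflection in $\Gamma_j$, written in the chart $\zeta_j$. The formula $\iota(\psi_j(1/\bar z))$ extends $\psi_j$ $K$-quasiconformally to a neighbourhood of $\overline\disk$. So condition (2) holds by Theorem \ref{th:weights}.

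For sharpness, consider the sector $0<\arg w<\pi(1+k)$. The map $re^{i\vartheta}\mapsto re^{-i\vartheta/K}$ takes it onto the complementary sector and fixes the boundary. Together with its inverse it is a $K$-quasiconformal reflection. Let $\riem_1$ be a bounded M\"obius image of the sector, placed inside a coordinate disk of $R$. If $z_0$ is the preimage of a vertex under the Riemann map $\psi$, then $|\psi'(z)|\asymp|z-z_0|^k$ near $z_0$. So $|\psi'|^{2-r}$ is not integrable for $r\ge2+2/k=4K/(K-1)$. Thus \eqref{eq:Bp} fails as soon as $p$ or $p'$ is at least $4K/(K-1)$.

Finally, the intersection of the intervals \eqref{eq:range} over all $K>1$ is $[4/3,4]$.
\end{proof}

\subsection{The jump isomorphism}
Let $\Gamma_\epsilon$ be the positively oriented boundaries of a smooth exhaustion of $\riem_1$, for example level curves of Green's functions. Following \cite{SS}, define
\[
\mathcal W^p=\Big\{h\in\mathcal D^p_{\mathrm{harm}}(\riem_1):\lim_{\epsilon\searrow0}\int_{\Gamma_\epsilon}h\,\alpha=0\ \text{for all }\alpha\in A(R)\Big\}
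\]
and
\[
J_q(\Gamma)h(z)=-\lim_{\epsilon\searrow0}\frac1{\pi i}\int_{\Gamma_\epsilon}\partial_wg(w;z,q)\,h(w),\qquad z\in R\setminus\Gamma .
\]

\begin{theorem}\label{th:jump}
The jump operator
\[
\mathfrak H:\mathcal W^p\to\mathcal D^p(\riem_1)\oplus\mathcal D^p(\riem_2)_q,\qquad
h\mapsto\big(J_q(\Gamma)h|_{\riem_1},\,J_q(\Gamma)h|_{\riem_2}\big)
\]
is bounded. It is injective, or surjective, exactly when \eqref{eq:main} is. In particular, for $p=2$ it is an isomorphism if and only if every $\Gamma_j$ is a quasicircle. For $K$-quasicircles it is an isomorphism in the range \eqref{eq:range}, and this range is sharp.
\end{theorem}
\begin{proof}
By Stokes' theorem, a function $h\in\mathcal D^p_{\mathrm{harm}}(\riem_1)$ lies in $\mathcal W^p$ if and only if $\mu=\dbar h$ lies in $V^p$. In that case Stokes' theorem and \eqref{eq:pompeiu} give
\[
\mathfrak Hh=\big(h-u_\mu|_{\riem_1},\,-u_\mu|_{\riem_2}\big).
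\]
Thus $\mathfrak H$ is bounded and has values in the stated space.

The map $\dbar:\mathcal W^p\to V^p$ is onto, since $u_\mu|_{\riem_1}$ is a preimage of $\mu$. Its kernel is $\mathcal D^p(\riem_1)$, on which $\mathfrak Hh=(h,0)$. Identify $\mathcal D^p(\riem_2)_q$ with $A^p_e(\riem_2)$ by differentiation. The map which $\mathfrak H$ induces on the quotients by $\mathcal D^p(\riem_1)$ is then $-T(\riem_1,\riem_2)$. So the two operators have isomorphic kernels and cokernels. The remaining claims follow from Theorems \ref{th:converse} and \ref{th:sharp}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ast} K. Astala, \emph{Area distortion of quasiconformal mappings}, Acta Math. 173 (1994), 37--60.
\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.
\bibitem{BP} J. Becker and Ch. Pommerenke, \emph{On the Hausdorff dimension of quasicircles}, Ann. Acad. Sci. Fenn. Ser. A I Math. 12 (1987), 329--333.
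\bibitem{BB} D. B\'ekoll\'e and A. Bonami, \emph{In\'egalit\'es \`a poids pour le noyau de Bergman}, C. R. Acad. Sci. Paris S\'er. A-B 286 (1978), A775--A778.
\bibitem{BIPS} I. Binder, O. Ivrii, I. Prause and S. Smirnov, \emph{Brennan's conjecture and the universal integral means spectrum}, arXiv:2610.23853.
\bibitem{Cha} M. Chaperon, \emph{On generating families}, The Floer memorial volume, Progr. Math. 133, Birkh\"auser, 1995, 283--296.
\bibitem{Che} Yu. V. Chekanov, \emph{Critical points of quasi-functions and generating families of Legendrian manifolds}, Funct. Anal. Appl. 30 (1996), 118--128.
\bibitem{CN} V. Chernov and S. Nemirovski, \emph{Legendrian links, causality, and the Low conjecture}, Geom. Funct. Anal. 19 (2010), 1320--1333.
\bibitem{Eps} D. B. A. Epstein, \emph{Curves on 2-manifolds and isotopies}, Acta Math. 115 (1966), 83--107.
\bibitem{FM} J. Feng and T. H. MacGregor, \emph{Estimates on integral means of the derivatives of univalent functions}, J. Analyse Math. 29 (1976), 203--231.
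\bibitem{GLV} V. M. Gol'dshtein, T. G. Latfullin and S. K. Vodop'yanov, \emph{Criteria for extension of functions of the class $L^1_2$ from unbounded plane domains}, Siberian Math. J. 20 (1979), 298--301.
\bibitem{HKT} P. Haj\l asz, P. Koskela and H. Tuominen, \emph{Sobolev embeddings, extensions and measure density condition}, J. Funct. Anal. 254 (2008), 1217--1234.
\bibitem{Hed} H. Hedenmalm, \emph{The dual of a Bergman space on simply connected domains}, J. Anal. Math. 88 (2002), 311--335.
\bibitem{Hor} L. H\"ormander, \emph{Fourier integral operators I}, Acta Math. 127 (1971), 79--183.
\bibitem{JK} D. Jerison and C. E. Kenig, \emph{The inhomogeneous Dirichlet problem in Lipschitz domains}, J. Funct. Anal. 130 (1995), 161--219.
\bibitem{Jon} P. W. Jones, \emph{Quasiconformal mappings and extendability of functions in Sobolev spaces}, Acta Math. 147 (1981), 71--88.
\bibitem{KRZ} P. Koskela, T. Rajala and Y. R.-Y. Zhang, \emph{A geometric characterization of planar Sobolev extension domains}, arXiv:1502.04139.
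\bibitem{Mer} S. Merenkov, \emph{On the Cauchy transform of the Bergman space}, arXiv:1305.4386.
\bibitem{NY} V. V. Napalkov, Jr. and R. S. Yulmukhametov, \emph{On the Hilbert transform in Bergman space}, Math. Notes 70 (2001), 61--70.
\bibitem{OAI} OpenAI, \emph{Brennan's conjecture and sharp inverse-square integral means}, preprint, September 24, 2026, github.com/openai/math.
\bibitem{Pom} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.
\bibitem{Pra} I. Prause, \emph{Quasidisks and twisting of the Riemann map}, preprint, 2017.
\bibitem{PS} I. Prause and S. Smirnov, \emph{Quasisymmetric distortion spectrum}, Bull. Lond. Math. Soc. 43 (2011), 267--277.
\bibitem{SSS} E. Schippers, M. Shirazi and W. Staubach, \emph{Schiffer comparison operators and approximations on Riemann surfaces bordered by quasicircles}, arXiv:1911.03647.
\bibitem{SS} E. Schippers and W. Staubach, \emph{Plemelj-Sokhotski isomorphism for quasicircles in Riemann surfaces and the Schiffer operator}, arXiv:1811.10715.
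\bibitem{SSsurvey} E. Schippers and W. Staubach, \emph{Analysis on quasidisks; a unified approach through transmission and jump problems}, arXiv:2009.01954.
\bibitem{SSscat} E. Schippers and W. Staubach, \emph{Scattering theory on Riemann surfaces I: Schiffer operators, cohomology, and index theorems}, arXiv:2506.08160.
\bibitem{Shv} P. Shvartsman, \emph{On Sobolev extension domains in $\mathbb R^n$}, J. Funct. Anal. 258 (2010), 2205--2245.
\bibitem{Vit} C. Viterbo, \emph{Symplectic topology as the geometry of generating functions}, Math. Ann. 292 (1992), 685--710.
\bibitem{WZ2} H. Wei and M. Zinsmeister, \emph{Cauchy integral, fractional Sobolev spaces and chord-arc curves}, arXiv:2506.04564.
\bibitem{WZ} H. Wei and M. Zinsmeister, \emph{Fractional Besov-Sobolev spaces on chord-arc curves}, arXiv:2601.01348.
\end{thebibliography}
\end{document}
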